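\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Kern}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Space}{\mathrm{X}}
\newcommand{\dist}{\varrho}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Bochner--Riesz means for Grushin operators and M\'etivier groups]{Critical Bochner--Riesz means and sharp almost everywhere convergence for Grushin operators and M\'etivier groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the classical Grushin operators, and for sublaplacians on Heisenberg and related groups, the Bochner--Riesz means are known to be bounded on $L^1$ when their order exceeds $(d-1)/2$, where $d$ is the topological dimension. We prove that they are of weak type $(1,1)$ at the critical order. We also determine, for every $p\in[2,\infty)$, the critical order for almost everywhere convergence on $L^p$. It is a piecewise linear function of $1/p$ which involves the topological dimension, the homogeneous dimension and the step. Both theorems hold for Grushin operators of arbitrary step in arbitrary dimensions, and on all M\'etivier groups.
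\end{abstract}

\maketitle

\section{Introduction}

Let $\Space=\R^{d_1}_{x'}\times\R^{d_2}_{x''}$, where $d_1,d_2\geq1$, and write $D'=-i\nabla_{x'}$, $D''=-i\nabla_{x''}$. We consider self-adjoint operators $L$ on $L^2(\Space)$ of the following two kinds.
\begin{enumerate}
\item[(G)] \emph{Grushin operators}: $L=-\Delta_{x'}+V(x',D'')$. Here $V(x',\xi)$ is a real polynomial, homogeneous of degree $2\sigma$ in $x'$ for some integer $\sigma\geq1$, homogeneous of degree $2$ in $\xi$, and positive when $x'\neq0$ and $\xi\neq0$. The main example is $-\Delta_{x'}-|x'|^{2\sigma}\Delta_{x''}$.
\item[(M)] \emph{Sublaplacians on M\'etivier groups}: $L=|D'+\frac12J_{D''}x'|^2$. Here $J_\xi$ is a real skew-symmetric matrix which depends linearly on $\xi\in\R^{d_2}$ and is invertible for $\xi\neq0$, and we set $\sigma=1$. The operator $L$ is left-invariant for the product $x\cdot y=(x'+y',x''+y''+\frac12[x',y'])$, where $\langle\xi,[x',y']\rangle=\langle J_\xi x',y'\rangle$. All Heisenberg and Heisenberg-type groups are included.
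\end{enumerate}
In both cases $L$ is homogeneous of degree $2$ for the dilations $\delta_r(x)=(rx',r^{1+\sigma}x'')$. The topological and the homogeneous dimension are
\[
d=d_1+d_2,\qquad Q=d_1+(1+\sigma)d_2 .
\]

We are interested in the Bochner--Riesz means $S_R^\kappa=(1-L/R^2)_+^\kappa$. They are bounded on $L^1(\Space)$ for $\kappa>(d-1)/2$ when $V=|x'|^2|\xi|^2$, by the work of Martini and Sikora \cite{MSi} and of Martini and M\"uller \cite{MM}, and also in case (M) \cite{He,MSt,MM24}. Our purpose is to answer two questions that come next: what happens on $L^1$ at the critical order, and for which orders the means of an $L^p$ function converge almost everywhere. Set
\[
\kappa(p)=\max\left\{0,\ \frac1{1+\sigma}\left(\frac{Q-1}2-\frac Qp\right),\ \frac{d-1}2-\frac Qp\right\}.
\]

\begin{thm}\label{thm:weak}
Let $\kappa=(d-1)/2$. Then $S_R^\kappa$ is of weak type $(1,1)$, uniformly in $R>0$. In particular, for all $f\in L^1(\Space)$, $S_R^\kappa f\to f$ in measure as $R\to\infty$.
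\end{thm}

\begin{thm}\label{thm:ae}
Let $2\leq p<\infty$ and $\kappa>0$.
\begin{enumerate}
\item[(i)] If $\kappa>\kappa(p)$, then, for every ball $B$ and all $f\in L^2\cap L^p(\Space)$,
\begin{equation}\label{eq:maximal}
\Bigl\|\sup_{R\geq1}|S_R^\kappa f|\Bigr\|_{L^2(B)}\leq C_{B,p,\kappa}\|f\|_p .
\end{equation}
Thus the means extend by continuity to $L^p(\Space)$, and $S_R^\kappa f\to f$ almost everywhere as $R\to\infty$ for all $f\in L^p(\Space)$.
\item[(ii)] If $\kappa<\kappa(p)$, then there is $f\in L^p(\Space)$ such that $\limsup_{R\to\infty}|S_R^\kappa f|=\infty$ on a set of positive measure.
\end{enumerate}
\end{thm}

The function in part (ii) satisfies $F(L)f\in L^2(\Space)$ for all $F\in C_c^\infty(\R)$, so its means are defined without ambiguity. We do not decide the borderline case $\kappa=\kappa(p)$. The order in Theorem~\ref{thm:weak} cannot be lowered, as we show at the end of the paper.

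For the Euclidean Laplacian, Theorem~\ref{thm:weak} is due to Christ \cite{Ch}; see \cite{CS} for elliptic operators on compact manifolds. To our knowledge it is new for every operator considered here, including the sublaplacian on the three-dimensional Heisenberg group. The abstract endpoint theorem of \cite{COSY} works with the doubling dimension, and so concerns the order $(Q-1)/2$. On Heisenberg-type groups, the wave estimates of M\"uller and Seeger \cite{MSe} bound the dyadic pieces of the critical multiplier uniformly on $L^1$, but these bounds cannot be summed. For non-endpoint results when $\sigma>1$, under restrictions on $V$ and on the dimensions, see \cite{DM1,DM2}.

The Euclidean counterpart of Theorem~\ref{thm:ae} is the theorem of Carbery, Rubio de Francia and Vega \cite{CRV}, where the critical order is $\max\{0,(d-1)/2-d/p\}$. On Heisenberg groups, Gorges and M\"uller \cite{GM} proved almost everywhere convergence for
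\[
\kappa>\max\left\{0,\ \frac{d-1}{Q-1}\left(\frac{Q-1}2-\frac Qp\right)\right\},
\]
and Horwich and Martini \cite{HM} obtained a range of the same shape on Heisenberg-type groups. Theorem~\ref{thm:ae} shows that the exponent $2Q/(Q-1)$ of \cite{GM}, up to which all positive orders converge, is optimal, and it improves their result for every larger finite $p$. For instance, on the three-dimensional Heisenberg group $\kappa(p)$ equals $3/4-2/p$ for $8/3\leq p\leq8$ and $1-4/p$ for $p\geq8$, while \cite{GM} requires $\kappa>1-8/(3p)$. The factor $1/(1+\sigma)$ is reminiscent of the halving of the critical order found for the Hermite operator \cite{CDHLY} and the twisted Laplacian \cite{JLR}. For the different problem of global $L^p$ bounds for the means and their maximal function, see \cite{Nie,MNSS,Sin}.

\section{Structure of the proof}

We write $\Kern_A$ for the integral kernel of an operator $A$, $\dist$ for the control distance of $L$, and $B(y,r)$ for the $\dist$-balls. Set $\ell(y,r)=r+|y'|$ in case (G) and $\ell(y,r)=r$ in case (M). The following facts are standard; see \cite{RS} for (G), \cite{VSC} for (M), and \cite{DOS,Sik} for the consequences of Gaussian heat kernel bounds.

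The ball $B(0,r)$ is comparable to the box $B_r=\{|x'|<r,\ |x''|<r^{1+\sigma}\}$, and
\begin{equation}\label{eq:balls}
|B(y,r)|\sim r^d\ell(y,r)^{\sigma d_2},\qquad \dist(y,y+(0,u))\lesssim r\quad\text{if }|u|\lesssim r\,\ell(y,r)^\sigma .
\end{equation}
If $G$ is even and bounded and $\supp\hat G\subseteq[-r,r]$, then $\Kern_{G(\sqrt L)}$ is supported where $\dist\leq r$ (finite propagation speed). If $G$ is an even Schwartz function, then for all $N$
\begin{equation}\label{eq:schwartz}
|\Kern_{G(\sqrt L)}(x,y)|\lesssim|B(y,1)|^{-1}(1+\dist(x,y))^{-N},
\end{equation}
the constant being a Schwartz seminorm of $G$. Finally, if $\supp F\subseteq[1/2,2]$, then
\begin{equation}\label{eq:rough}
\sup_y\|(1+\dist(\cdot,y))^N\Kern_{F(L)}(\cdot,y)\|_1\lesssim\|F\|_{C^{N+Q}}.
\end{equation}

Following \cite{MM}, we truncate the multipliers along the spectrum of $D''$. Fix a real $\psi\in C_c^\infty(\R^{d_2})$, supported where $1/2\leq|\xi|\leq2$, such that $\sum_{k\in\Z}\psi(2^k\xi)=1$ for $\xi\neq0$. For $M>0$ set
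\[
\psi_M=\psi(M^\sigma D'').
\]
Sums over $M$ always run over $\{2^{k/\sigma}:k\in\Z\}$. For $T\geq1$, we call $F$ a \emph{$T$-bump} if $\supp F\subseteq[1/2,2]$ and
\[
|F^{(n)}(\lambda)|\leq C_{n,N}\,T^n(1+T|\lambda-1|)^{-N}\qquad\text{for all }n,N.
\]
Estimates for $T$-bumps may depend on the constants $C_{n,N}$, but not on $T$. Both positive results rest on the following weighted estimate.

\begin{prp}\label{prp:kernel}
Let $M>0$ and $y\in\Space$, with $y=0$ in case {\rm(M)}. Let $F$ be a bounded Borel function supported in $[1/2,2]$. Then $F(L)\psi_M=0$ unless $M\gtrsim1$, and
\begin{equation}\label{eq:plancherel}
\|\Kern_{F(L)\psi_M}(\cdot,y)\|_2\lesssim M^{-\sigma d_2/2}\|F\|_2 .
\end{equation}
If $F$ is a $T$-bump, then, for all $N$,
\begin{equation}\label{eq:weighted}
\|w(\cdot,y)^N\Kern_{F(L)\psi_M}(\cdot,y)\|_2\lesssim M^{-\sigma d_2/2}\,T^{-1/2},
\end{equation}
where
\[
w(x,y)=1+\frac{|x'|+|y'|}M+\frac{|x'-y'|}T+\frac{|x''-y''|}{TM^\sigma}.
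\]
\end{prp}

For $V=|x'|^2|\xi|^2$, estimates with the weight $|x''-y''|$ are obtained in \cite{MM} from identities and bounds for Hermite functions, and their use for localizing truncated kernels is developed in \cite{Nie}. No comparable information on eigenfunctions is available for general $V$. We replace it by an averaging argument in the parameter $|\xi|$.

Proposition~\ref{prp:kernel} has no loss in $T$, and it yields an $L^1$ bound which improves as $M$ decreases. To prove Theorem~\ref{thm:weak}, we use this gain to regularize the pieces of a Calder\'on--Zygmund decomposition in the variable $x''$. For the regularized pieces, \eqref{eq:plancherel} compensates for the factor $\ell(y,r)^{\sigma d_2}$ in \eqref{eq:balls}. The $L^2$ method of Christ \cite{Ch}, in the form given by Tao \cite{Tao}, then runs as it does in dimension $d$.

For Theorem~\ref{thm:ae}(i) we reduce, as in \cite{CRV,GM,HM}, to a trace estimate. We do not use power weights. Instead we treat each $M$ separately, by combining \eqref{eq:weighted} with the next result.

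\begin{prp}\label{prp:trace}
For all $R\geq1$, $M>0$, and all intervals $I\subseteq[1/2,4]$,
\[
\|\one_{B_R}\one_I(L)\psi_M\|_{2\to2}^2\lesssim|I|\,R\,\bigl(1+(R/M)^\sigma\bigr)\min\{1,R^{1+\sigma}M^{-\sigma}\}^{d_2}.
\]
\end{prp}

Theorem~\ref{thm:ae}(ii) comes from a wave of frequency $1/h$ which focuses at the origin. Observing it on $B_r$, with $r$ close to $h^{1/(1+\sigma)}$ or to $h$, gives the two nontrivial terms in $\kappa(p)$.

\section{Weighted estimates and spectral averaging}

Until further notice we consider case (G). The partial Fourier transform $f\mapsto\hat f$ in $x''$ turns $L$ into the family $L_\xi=-\Delta_{x'}+V(x',\xi)$. Since $V\sim|x'|^{2\sigma}|\xi|^2$, scaling gives $L_\xi\gtrsim|\xi|^{2/(1+\sigma)}$. This proves the first assertion of Proposition~\ref{prp:kernel}, and we assume from now on that $M\gtrsim1$. By translation invariance we also assume that $y''=0$.

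The substitution $x''\mapsto M^\sigma x''$ transforms $\psi_M$ into $\psi(D'')$, and $L$ into
\[
P=-\Delta_{x'}+V(x'/M,D''),\qquad\text{with fibres}\qquad P_\xi=-\Delta_{x'}+V(x'/M,\xi).
\]
It also accounts for the factor $M^{-\sigma d_2/2}$ in \eqref{eq:plancherel} and \eqref{eq:weighted}. Set
\[
\Lambda=1+|y'|/M,\qquad g=\Kern_{e^{-P}\psi(D'')}(\cdot,y).
\]

\begin{lem}\label{lem:heat}
Every Schwartz seminorm of $g(y+\cdot)$ is $O(\Lambda^{-N})$ for all $N$, uniformly in $M$ and $y'$.
\end{lem}
\begin{proof}
By the Feynman--Kac formula,
\[
\hat g(x',\xi)=\frac{\psi(\xi)\,e^{-|x'-y'|^2/4}}{(4\pi)^{d_1/2}}\,\mathbb E\,e^{-\mathcal V},\qquad \mathcal V=\int_0^1V\Bigl(\frac{y'+s(x'-y')+\beta_s}M,\xi\Bigr)\,ds,
\]
where $\beta$ is a Brownian bridge from $0$ to $0$. Let $Z=1+|x'-y'|+\sup_s|\beta_s|$. For $|\xi|\sim1$, each derivative of $e^{-\mathcal V}$ in $(x',\xi)$ is bounded by $C(\Lambda Z)^Ce^{-\mathcal V}$. If $Z\leq|y'|/2$, then $\mathcal V\gtrsim|y'/M|^{2\sigma}$; otherwise $\Lambda\lesssim Z$. In either case $e^{-\mathcal V}\lesssim(Z/\Lambda)^N$ for all $N$. All moments of $\sup_s|\beta_s|$ are finite, and the Gaussian absorbs the powers of $|x'-y'|$, so the lemma follows.
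\end{proof}

The operator $P_\xi$ increases with $|\xi|$, but not strictly, because $V$ vanishes at $x'=0$. We repair this by dilating slowly around $y'$ as $|\xi|$ grows. Let $K=C_0\Lambda^2$, with $C_0$ a large constant, and define unitary operators on $L^2(\R^{d_1})$ by
\[
U_t\phi(x')=e^{-d_1t/(2K)}\phi\bigl(y'+e^{-t/K}(x'-y')\bigr).
\]
With the notation $z=x'/M$, $z_0=y'/M$, we have
\begin{equation}\label{eq:family}
H_\xi(t):=U_tP_{e^t\xi}U_t^{-1}=-e^{2t/K}\Delta_{x'}+e^{2t}\,V\bigl(e^{-t/K}z+(1-e^{-t/K})z_0,\xi\bigr).
\end{equation}
The next lemma is a spectral averaging estimate in the sense of \cite{CHM}. Its proof uses the complex dilations of \cite{AC}.

\begin{lem}\label{lem:averaging}
Let $|\eta|=1$, $\phi\in L^2(\R^{d_1})$, and let $F$ be a bounded Borel function supported in $(1/4,\infty)$. Then
\[
\int_{-1}^1(1-t^2)\,\|F(H_\eta(t))\phi\|_2^2\,dt\lesssim K^2\|F\|_2^2\,\|\phi\|_2^2 .
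\]
\end{lem}
\begin{proof}
Let $\mathcal Q$ be the common form domain of the $P_\xi$, $\xi\neq0$, and let $e^{-1}\leq|\xi|\leq e$. Since $V$ is a polynomial, the right-hand side of \eqref{eq:family} is an entire function of $t$ with values in the bounded operators $\mathcal Q\to\mathcal Q^*$. Since $|z_0|\leq K$,
\begin{equation}\label{eq:formbound}
|\langle H_\xi(t)u,u\rangle|\lesssim\langle(1+P_\xi)u,u\rangle\qquad\text{for complex }t\text{ with }|t|\leq1,
\end{equation}
with a constant independent of $M$ and $y'$. By Euler's identity,
\[
KH_\xi'(0)=2P_\xi+(2K-2-2\sigma)V(z,\xi)+\langle z_0,\nabla_zV(z,\xi)\rangle .
\]
Young's inequality bounds the modulus of the last term by $C|z_0||z|^{2\sigma-1}\leq\frac14+C'\Lambda^2V(z,\xi)$. Hence, if $C_0$ is large enough,
\begin{equation}\label{eq:positive}
KH_\xi'(0)\geq2P_\xi-\tfrac14 .
\end{equation}

Let $\Re\zeta\geq1/4$ and $\Im\zeta>0$. Take $u\in\mathcal Q$ with $\|u\|_2=1$, and put $E=\langle P_\xi u,u\rangle$. By \eqref{eq:formbound} and Cauchy's estimates, for $0<\tau\leq1/2$,
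\[
\langle(H_\xi(-i\tau)-\zeta)u,u\rangle=E-\Re\zeta-i\bigl(\tau\langle H_\xi'(0)u,u\rangle+\Im\zeta\bigr)+O(\tau^2(1+E)).
\]
If $E\leq3/16$, then $|E-\Re\zeta|\geq1/16$. If $E\geq3/16$, then $\langle H_\xi'(0)u,u\rangle\gtrsim(1+E)/K$ by \eqref{eq:positive}. So there is $c>0$ such that the left-hand side has modulus $\gtrsim\tau(1+E)/K$ when $0<\tau\leq c/K$. By the Lax--Milgram theorem, $H_\xi(-i\tau)-\zeta:\mathcal Q\to\mathcal Q^*$ is then invertible, and its inverse has norm $O(K/\tau)$ on $L^2$. The same holds for $H_\eta(s-i\tau)-\zeta$ when $-1\leq s\leq1$, because $H_\eta(s-i\tau)=U_sH_{e^s\eta}(-i\tau)U_s^{-1}$. For $\tau=0$, invertibility follows from self-adjointness.

Consequently the function
\[
t\mapsto(1-t^2)\,\langle(H_\eta(t)-\zeta)^{-1}\phi,\phi\rangle
\]
is holomorphic near the rectangle $|\Re t|\leq1$, $-c/K\leq\Im t\leq0$. It is $O(K^2\|\phi\|_2^2)$ on the lower side, and also on the vertical sides, where $|1-t^2|\lesssim|\Im t|$. By Cauchy's theorem its integral over $[-1,1]$ is $O(K^2\|\phi\|_2^2)$.

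Let $\nu_t$ be the spectral measure of $H_\eta(t)$ at $\phi$, and $\nu=\int_{-1}^1(1-t^2)\nu_t\,dt$. Taking imaginary parts, we find that the Poisson integral of $\nu$ is $O(K^2\|\phi\|_2^2)$ for $\Re\zeta\geq1/4$. So $\nu$ has a density with this bound on $(1/4,\infty)$, which is the assertion.
\end{proof}

\begin{cor}\label{cor:averaging}
For $F$ as in Lemma~\ref{lem:averaging}, all multiindices $\beta$ and all $N$,
\[
\|F(P)[(x-y)^\beta g]\|_2\lesssim\Lambda^{-N}\|F\|_2 .
\]
\end{cor}
\begin{proof}
Let $v=(x-y)^\beta g$ and $\phi_\eta(t)=U_t\hat v(\cdot,e^t\eta)$. Then $\phi_\eta(t)=0$ unless $|t|\leq\log2$, and $\|\phi_\eta'(t)\|_2\lesssim\Lambda^{-N}$ for all $N$ by Lemma~\ref{lem:heat}. By Plancherel's theorem and polar coordinates,
\begin{align*}
\|F(P)v\|_2^2&\lesssim\int_{|\eta|=1}\int_{|t|\leq\log2}\|F(H_\eta(t))\phi_\eta(t)\|_2^2\,dt\,d\eta\\
&\lesssim\int_{|\eta|=1}\int_{-1}^1\int_{|t|\leq\log2}\|F(H_\eta(t))\phi_\eta'(s)\|_2^2\,dt\,ds\,d\eta,
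\end{align*}
where we used $\phi_\eta(t)=\int_{-1}^t\phi_\eta'(s)\,ds$. Now apply Lemma~\ref{lem:averaging} to the inner integral.
\end{proof}

\begin{lem}\label{lem:weights}
If $F$ is a $T$-bump, then, for all multiindices $\alpha$ and all $n,N$,
\begin{align}
\|(x-y)^\alpha F(P)g\|_2&\lesssim T^{|\alpha|-1/2}\Lambda^{-N},\label{eq:w1}\\
\|(1+|x'|/M)^nF(P)g\|_2&\lesssim T^{-1/2}\Lambda^{-N}.\label{eq:w2}
\end{align}
\end{lem}
\begin{proof}
All functions in this proof have partial Fourier transform supported where $1/2\leq|\xi|\leq2$. Up to constant factors, the nonzero iterated commutators of $P$ with coordinate functions have fibres $\partial_{x'_j}$, $1$, $\partial_{\xi_j}V(x'/M,\xi)$ and $\partial_{\xi_j}\partial_{\xi_k}V(x'/M,\xi)$. For each such commutator $A$, the operator $(1+P)^{-1/2}A(1+P)^{-1/2}$ is uniformly bounded on our functions.

Let $G=(P-\zeta)^{-1}$, where $\zeta=\lambda+i\tau$, $1/2\leq\lambda\leq2$ and $0<|\tau|\leq1$. Since $[x_j,G]=-G[x_j,P]G$, the function $(x-y)^\alpha Gg$ is a linear combination of terms
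\[
GA_1GA_2\cdots A_kG[(x-y)^\beta g],\qquad k+|\beta|\leq|\alpha|,
\]
with commutators $A_1,\dots,A_k$ as above. We have $\|(1+P)G\|\lesssim|\tau|^{-1}$. The function $s\mapsto(1+s)^{1/2}(s-\zeta)^{-1}$ is bounded on $[0,\infty)\setminus[1/3,3]$ and has $L^2$ norm $O(|\tau|^{-1/2})$ on $[1/3,3]$. Applying Lemma~\ref{lem:heat} and Corollary~\ref{cor:averaging} to the last resolvent, we obtain
\begin{equation}\label{eq:resolvent}
\|(x-y)^\alpha(P-\zeta)^{-1}g\|_2\lesssim|\tau|^{-|\alpha|-1/2}\Lambda^{-N}.
\end{equation}
Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$, and set
\[
\tilde F(\lambda+i\tau)=\chi(T\tau)\sum_{k\leq|\alpha|+1}F^{(k)}(\lambda)\frac{(i\tau)^k}{k!}.
\]
Then $|\bar\partial\tilde F|\lesssim T\,|T\tau|^{|\alpha|+1}(1+T|\lambda-1|)^{-2}\one_{\{|\tau|\leq1/T\}}$. Inserting this and \eqref{eq:resolvent} into the Helffer--Sj\"ostrand formula $F(P)=\pi^{-1}\iint\bar\partial\tilde F(\zeta)(P-\zeta)^{-1}\,d\lambda\,d\tau$ gives \eqref{eq:w1}.

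For \eqref{eq:w2}, let $W_n=(1+|x'/M|^2)^{n\sigma/2}$, so that $|\nabla W_n|\lesssim W_n$. If $u$ is in the range of $\one_{[0,2]}(P_\xi)$, then $u$ is a Schwartz function, $P_\xi u$ is in the same range, and
\[
\|V(x'/M,\xi)^{1/2}W_nu\|_2^2\leq\langle P_\xi W_nu,W_nu\rangle=\Re\langle W_nP_\xi u,W_nu\rangle+\|u\nabla W_n\|_2^2 .
\]
By induction on $n$, we get $\|W_nu\|_2\lesssim\|u\|_2$ for all such $u$. So \eqref{eq:w2} follows from \eqref{eq:w1} with $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:kernel}]
In case (G) we have $\Kern_{F(P)\psi(D'')}(\cdot,y)=F_1(P)g$, where $F_1(\lambda)=e^\lambda F(\lambda)$. It suffices to apply Corollary~\ref{cor:averaging} and Lemma~\ref{lem:weights} to $F_1$, and to undo the substitution in $x''$.

In case (M), let $\tilde L$ be the Grushin operator with $V(x',\xi)=\frac14|J_\xi x'|^2$. The heat kernels of $L_\xi$ and $\tilde L_\xi$ with pole at the origin coincide. Indeed, by \cite{Cy} and by Mehler's formula, both equal
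\[
\det\Bigl(\frac{|J_\xi|}{4\pi\sinh(t|J_\xi|)}\Bigr)^{1/2}\exp\Bigl(-\frac14\bigl\langle|J_\xi|\coth(t|J_\xi|)x',x'\bigr\rangle\Bigr).
\]
If $k$ denotes this function at $t=1$, then $e^{-tL_\xi}k=e^{-t\tilde L_\xi}k$ for all $t>0$, and hence $F_1(L_\xi)k=F_1(\tilde L_\xi)k$ for all bounded Borel $F_1$. Thus $\Kern_{F(L)\psi_M}(\cdot,0)=\Kern_{F(\tilde L)\psi_M}(\cdot,0)$, and we are back in case (G).
\end{proof}

\section{From weighted estimates to weak type}

In this section $\kappa=(d-1)/2$, and $L$ is of either kind. Fix a function in $C_c^\infty(\R^{d_2})$ with integral $1$, supported in the unit ball, and let $\varphi$ be its Fourier transform. For $A>0$, the operator $\Pi_A=\varphi(A^\sigma D'')$ is then a convolution in $x''$ with a function supported where $|x''|\leq A^\sigma$.

\begin{lem}\label{lem:split}
Let $A>0$ and $T\geq1$. If $F$ is a $T$-bump, then, for all $y\in\Space$,
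\begin{equation}\label{eq:high}
\|\Kern_{F(L)(1-\Pi_A)}(\cdot,y)\|_1\lesssim T^\kappa\,(A/\ell(y,T))^{1/2}.
\end{equation}
If $|n(\lambda)|\lesssim(1+T|\lambda-1|)^{-2d_1}$ for $\lambda\geq0$, then
\begin{equation}\label{eq:low}
\|n(\sqrt L)\Pi_A\|_{1\to2}^2\lesssim T^{-1}A^{-\sigma d_2}.
\end{equation}
\end{lem}
\begin{proof}
In case (M) the operators are left-invariant, so only $y=0$ has to be considered. For large $N$,
\[
\int_\Space w(x,y)^{-2N}\,dx\lesssim\frac{\min\{T,M\}^{d_1}(TM^\sigma)^{d_2}}{1+|y'|/M}\lesssim T^dM^{\sigma d_2}\,\frac M{\ell(y,T)}.
\]
So \eqref{eq:weighted} and the Cauchy--Schwarz inequality give
\[
\|\Kern_{F(L)\psi_M}(\cdot,y)\|_1\lesssim T^\kappa(M/\ell(y,T))^{1/2}.
\]
Since $\varphi(0)=1$, on the range of $\psi_M$ the operator $1-\Pi_A$ agrees with convolution in $x''$ by a measure of total variation $O(\min\{1,A/M\})$. Summation over $M$ gives \eqref{eq:high}.

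The heat kernel of $L_\xi$ is dominated by the Euclidean one. Hence $\|e^{-tL}\psi_M\|_{1\to2}\lesssim t^{-d_1/4}M^{-\sigma d_2/2}$, and integration in $t$ gives $\|(1+L)^{-d_1}\psi_M\|_{1\to2}\lesssim M^{-\sigma d_2/2}$. We use this bound for $\lambda\notin[1/2,2]$, where $|n(\sqrt\lambda)|\lesssim T^{-1}(1+\lambda)^{-d_1}$, and \eqref{eq:plancherel} for $\lambda\in[1/2,2]$. The result is
\[
\|n(\sqrt L)\psi_M\|_{1\to2}\lesssim T^{-1/2}M^{-\sigma d_2/2}.
\]
On the range of $\psi_M$, the operator $\Pi_A$ has $L^2$ norm $O((1+A/M)^{-N})$. Summation over $M$ gives \eqref{eq:low}.
\end{proof}

The following decomposition is a variant of the one in \cite{Tao}.

\begin{lem}\label{lem:decomposition}
There are even functions $m_j,n_j$, $j\geq0$, with Fourier transforms supported in $[-2^j,2^j]$, such that $(1-\lambda^2)_+^\kappa=\sum_jm_j(\lambda)$, $m_j(1)=0$, and, for $\lambda\geq0$ and all $k,N$,
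\begin{gather}
|m_j^{(k)}(\lambda)|\lesssim2^{j(k-\kappa)}(1+2^j|\lambda-1|)^{-N},\label{eq:mj}\\
n_j(\lambda)\sim(1+2^j|\lambda-1|)^{-2d_1}.\label{eq:nj}
\end{gather}
\end{lem}
\begin{proof}
The Fourier transform of $(1-\lambda^2)_+^\kappa$ is smooth, and for $|t|\geq1$ it equals $e^{it}a_+(t)+e^{-it}a_-(t)$ with symbols $a_\pm$ of order $-\kappa-1$. A dyadic partition of unity in $t$ therefore gives functions $\tilde m_j$ with all the properties required of $m_j$, except for the vanishing at $1$.

Let $\phi\geq0$ be an even Schwartz function with $\phi(0)>0$ and $\supp\hat\phi\subseteq[-1,1]$. Let $\phi_j$ be the multiple of $\phi(2^j(\lambda-1))+\phi(2^j(\lambda+1))$ with $\phi_j(1)=1$. The numbers $c_j=\sum_{l\leq j}\tilde m_l(1)=-\sum_{l>j}\tilde m_l(1)$ are $O(2^{-j\kappa})$. So we can take $m_j=\tilde m_j-c_j\phi_j+c_{j-1}\phi_{j-1}$, with $c_{-1}=0$. Finally take $n_j(\lambda)=n(2^j(\lambda-1))+n(2^j(\lambda+1))$, where $n=\phi*(1+|\cdot|)^{-2d_1}$.
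\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
By homogeneity we take $R=1$. Let $f$ be bounded and compactly supported, and let $\alpha>0$.

We use a system of dyadic cubes on the doubling space $\Space$ \cite{Ch90}. This is a sequence of nested partitions of $\Space$, up to null sets, such that a cube of generation $i\geq0$ lies between two concentric balls of radii comparable to $2^i$. Select the maximal cubes on which the mean of $|f|$ exceeds $\alpha$, and cover the rest of $\Space$ by cubes of generation $0$. We obtain a partition into cubes $\Omega_\nu$, with centres $y_\nu$ and generations $i_\nu$. Put $f_\nu=f\one_{\Omega_\nu}$ and $\ell_\nu=\ell(y_\nu,2^{i_\nu})$. By \eqref{eq:balls},
\begin{equation}\label{eq:cz}
\|f_\nu\|_1\lesssim\alpha\,2^{i_\nu d}\ell_\nu^{\sigma d_2},\qquad\sum_{\nu\,:\,i_\nu>0}|\Omega_\nu|\leq\|f\|_1/\alpha .
\end{equation}
By finite propagation speed, $\sum_\nu\sum_{j<i_\nu}m_j(\sqrt L)f_\nu$ is supported in a set of measure $O(\|f\|_1/\alpha)$. It remains to treat the terms with $j\geq i_\nu$.

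Let $\chi\in C_c^\infty(1/2,2)$ equal $1$ near $1$. By \eqref{eq:schwartz} and \eqref{eq:mj}, the operators $(1-\chi(L))m_j(\sqrt L)$ have norm $O(2^{-j})$ on $L^1$, so they can be discarded. The function $F_j(\lambda)=2^{j\kappa}\chi(\lambda)m_j(\sqrt\lambda)$ is a $2^j$-bump which vanishes at $1$. Set $\epsilon=\kappa/(\sigma d_2)$ and $A_{\nu,s}=2^{-\epsilon s}\ell_\nu$. What is left is $\sum_{s\geq0}(u_s+v_s)$, where
\begin{align*}
u_s&=\sum_\nu2^{-(i_\nu+s)\kappa}F_{i_\nu+s}(L)(1-\Pi_{A_{\nu,s}})f_\nu,\\
v_s&=\sum_\nu2^{-(i_\nu+s)\kappa}F_{i_\nu+s}(L)\Pi_{A_{\nu,s}}f_\nu .
\end{align*}
For $y\in\Omega_\nu$ we have $\ell(y,2^{i_\nu+s})\gtrsim\ell_\nu$. So \eqref{eq:high} gives $\|u_s\|_1\lesssim2^{-\epsilon s/2}\|f\|_1$.

As for $v_s$, from $F_j(1)=0$ and \eqref{eq:nj} we deduce that, for all $\lambda\geq0$,
\[
\sum_{i\geq0}\left|\frac{F_{i+s}(\lambda^2)}{n_i(\lambda)}\right|^2\lesssim\sum_{j\geq0}\frac{(2^j|\lambda-1|)^2}{(1+2^j|\lambda-1|)^4}\lesssim1 .
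\]
By the spectral theorem, $\|\sum_iF_{i+s}(L)h_i\|_2^2\lesssim\sum_i\|n_i(\sqrt L)h_i\|_2^2$ for all $h_i\in L^2(\Space)$. Moreover, by \eqref{eq:balls} and finite propagation speed, $n_{i_\nu}(\sqrt L)\Pi_{A_{\nu,s}}f_\nu$ is supported in $B(y_\nu,C2^{i_\nu})$. Within each generation these balls have bounded overlap. Hence, by \eqref{eq:low} and \eqref{eq:cz},
\begin{align*}
\|v_s\|_2^2&\lesssim\sum_\nu2^{-2(i_\nu+s)\kappa}\|n_{i_\nu}(\sqrt L)\Pi_{A_{\nu,s}}f_\nu\|_2^2\\
&\lesssim\sum_\nu2^{-2(i_\nu+s)\kappa}\,2^{-i_\nu}\,2^{s\kappa}\ell_\nu^{-\sigma d_2}\,\|f_\nu\|_1^2\lesssim2^{-s\kappa}\alpha\|f\|_1,
\end{align*}
because $2\kappa+1=d$. Summing over $s$, we get $\|\sum_su_s\|_1\lesssim\|f\|_1$ and $\|\sum_sv_s\|_2^2\lesssim\alpha\|f\|_1$. Chebyshev's inequality gives the weak type estimate. Convergence in measure follows from it and from convergence in $L^2$ on the dense subspace $L^1\cap L^2$.
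\end{proof}

\section{The maximal estimate}

\begin{proof}[Proof of Proposition~\ref{prp:trace}]
We use a positive commutator argument of Putnam--Kato type. The unitary group $\mathcal U_su=e^{Qs/2}\,u\circ\delta_{e^s}$ has generator
\[
\mathcal A=\langle x',\nabla_{x'}\rangle+(1+\sigma)\langle x'',\nabla_{x''}\rangle+Q/2 .
\]
Choose a smooth nondecreasing function $\theta$, with $\theta'$ compactly supported, such that $\lambda\theta'(\lambda)\geq1$ on $I$ and $0\leq\theta\lesssim|I|$. By homogeneity, $\langle\theta(e^{2s}L)u,u\rangle=\langle\theta(L)\mathcal U_su,\mathcal U_su\rangle$. Differentiation at $s=0$ gives, for $u$ in the domain of $\mathcal A$,
\begin{equation}\label{eq:virial}
\|\one_I(L)u\|_2^2\leq\langle L\theta'(L)u,u\rangle=\Re\langle\theta(L)u,\mathcal Au\rangle\lesssim|I|\,\|u\|_2\|\mathcal Au\|_2 .
\end{equation}

Let $f\in C_c^\infty(B_R)$ with $\|f\|_2=1$. Put $v=\psi_Mf$, $u=e^{-L}v$, $\gamma=R^{1+\sigma}M^{-\sigma}$ and $\beta=\min\{1,\gamma\}^{d_2/2}$. By Plancherel's theorem and the Cauchy--Schwarz inequality in $x''$, the norms of $\hat f$ and $\nabla_\xi\hat f$ in $L^2(\{|\xi|\leq2M^{-\sigma}\})$ are $O(\beta)$ and $O(\beta R^{1+\sigma})$, respectively. Therefore
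\[
\|v\|_2\lesssim\beta,\qquad\|\langle x'',\nabla_{x''}\rangle v\|_2\lesssim(1+\gamma)\beta .
\]
Let $X_j=\partial_{x'_j}$ in case (G) and $X_j=\partial_{x'_j}+\frac i2(J_{D''}x')_j$ in case (M). Since $X_j^*X_j\leq L$, the operators $e^{-L}X_j$ are bounded on $L^2$. In both cases $\langle x',\nabla_{x'}\rangle v=\sum_jX_j(x'_jv)-d_1v$, and $|x'|\leq R$ on $\supp v$. As $\mathcal Ae^{-L}=e^{-L}\mathcal A+2Le^{-L}$, we conclude that $\|\mathcal Au\|_2\lesssim(R+\gamma)\beta$. Now \eqref{eq:virial} gives $\|\one_I(L)\psi_Mf\|_2^2\lesssim|I|(R+\gamma)\beta^2$, which is the dual form of the assertion.
\end{proof}

\begin{prp}\label{prp:square}
Let $2\leq p<\infty$, $a=1/2-1/p$ and $\epsilon>0$. Let $T\geq4$, and let $F$ be a real $T$-bump supported where $|\lambda-1|\leq2/T$. Then, for $1\leq R\leq T^2$ and $f\in L^2\cap L^p(\Space)$,
\begin{equation}\label{eq:square}
T\int_1^2\|F(L/r)f\|_{L^2(B_R)}^2\,dr\lesssim T^{2\kappa(p)+\epsilon}R^{2aQ}\|f\|_p^2 .
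\end{equation}
\end{prp}
\begin{proof}
Since $\epsilon$ is arbitrary, we may lose factors $T^{C\epsilon}$. By homogeneity, our kernel estimates hold for $F(L/r)$ uniformly in $r\in[1,2]$. By \eqref{eq:rough} and Schur's test, the part of the kernel where $\dist\geq T^{1+\epsilon}$ has norm $O(T^{-N})$ on $L^p$ for all $N$. So we may assume that $f$ is supported in $B_{CT^\epsilon(R+T)}$.

We now insert $\sum_M\psi_M$, where only $M\gtrsim1$ contributes. For any $f_1\in L^2(\Space)$, the spectral theorem gives $T\int_1^2\|F(L/r)f_1\|_2^2\,dr\lesssim\|f_1\|_2^2$. Each $F(\cdot/r)$ is supported in an interval of length $O(1/T)$. So Proposition~\ref{prp:trace} yields
\begin{equation}\label{eq:energy}
T\int_1^2\|F(L/r)\psi_Mf_1\|_{L^2(B_R)}^2\,dr\lesssim e(M)\|f_1\|_2^2,
\end{equation}
where
\[
e(M)=\min\Bigl\{1,\ \frac RT\bigl(1+(R/M)^\sigma\bigr)\min\{1,R^{1+\sigma}M^{-\sigma}\}^{d_2}\Bigr\}.
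\]

Suppose that $M\leq T$ and $y\in B_R$. By \eqref{eq:weighted}, the $L^2$ norm of $\Kern_{F(L/r)\psi_M}(\cdot,y)$ is $O(T^{-N})$ outside the set
\[
E_M=\bigl\{|x'|\leq CT^{2\epsilon}(R+M),\ |x''|\leq CT^{2\epsilon}(R^{1+\sigma}+TM^\sigma)\bigr\}.
\]
In case (M) we use here that, if $x=y\cdot z$ and $w(z,0)\leq T^\epsilon$, then $|[y',z']|\lesssim R^2+|z'|^2\leq R^2+T^{2\epsilon}TM$. Since $F(L/r)\psi_M$ is self-adjoint and $\|f\|_2\lesssim T^C\|f\|_p$, we can thus replace $f$ by $f_1=f\one_{E_M}$ with a negligible error. For $M>T$ we take $f_1=f$. In both cases H\"older's inequality gives
\[
\|f_1\|_2^2\lesssim T^{C\epsilon}R^{2aQ}\,v(\min\{M,T\})^{2a}\,\|f\|_p^2,
\]
where
\[
v(M)=(1+M/R)^{d_1}(1+TM^\sigma R^{-1-\sigma})^{d_2}.
\]
The function $e$ is nonincreasing and $e(M)\lesssim T^C/M$, so the summation over $M$ costs only a power of $\log T$. It remains to show that
\begin{equation}\label{eq:exponents}
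e(M)\,v(M)^{2a}\lesssim T^{2\kappa(p)}\qquad\text{for }1\lesssim M\leq T.
\end{equation}
Note that
\[
2\kappa(p)=\max\Bigl\{0,\ \frac{2aQ-1}{1+\sigma},\ 2aQ-1-\sigma d_2\Bigr\}\geq2ad_2-1,
\]
because $Q\geq(1+\sigma)d_2$.

If $M\leq R$, put $\tau=TM^\sigma R^{-1-\sigma}\leq T$. The left-hand side of \eqref{eq:exponents} is then $O((1+\tau)^{2ad_2-1})$, which suffices. If $1\leq R\leq M\leq T$, it is at most a constant times
\[
\frac RT\,\min\{1,R^{1+\sigma}M^{-\sigma}\}^{d_2}\,(M/R)^{2ad_1}\,(TM^\sigma R^{-1-\sigma})^{2ad_2}.
\]
The logarithm of this expression is affine in $(\log R,\log M)$ on either side of the line $R^{1+\sigma}=M^\sigma$. So its maximum is attained at one of the four vertices
\[
(R,M)=(1,1),\quad(T,T),\quad(T^{\sigma/(1+\sigma)},T),\quad(1,T).
\]
The corresponding values are $T^{2ad_2-1}$, $1$, $T^{(2aQ-1)/(1+\sigma)}$ and $T^{2aQ-1-\sigma d_2}$. This proves \eqref{eq:exponents}.
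\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}(i)]
By homogeneity it is enough to prove \eqref{eq:maximal} with $B_1$ in place of $B$. For $\lambda\geq0$ write
\[
(1-\lambda)_+^\kappa=F_0(\lambda)+\sum_{T=4,8,16,\dots}T^{-\kappa}F_T(\lambda),
\]
where $F_0\in C_c^\infty(\R)$ and $F_T$ is as in Proposition~\ref{prp:square}. By \eqref{eq:schwartz}, the contribution of $F_0$ is dominated by the Hardy--Littlewood maximal function. For the other terms we use
\[
\sup_{1\leq r\leq2}|\phi(r)|^2\lesssim\int_1^2\bigl(T|\phi(r)|^2+T^{-1}|\phi'(r)|^2\bigr)\,dr,
\]
and we note that $\lambda F_T'(\lambda)/T$ is of the same kind as $F_T$. Since $\kappa>\kappa(p)$, it then suffices to show that, for $F$ as in Proposition~\ref{prp:square} and all $\epsilon>0$,
\[
\sum_{R^2=1,2,4,\dots}T\int_1^2\|F(L/(rR^2))f\|_{L^2(B_1)}^2\,dr\lesssim T^{2\kappa(p)+\epsilon}\|f\|_p^2 .
\]
There are $O(\log T)$ terms with $R\leq T^2$, and each of them is controlled by \eqref{eq:square} after a dilation by $R$.

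For the terms with $R>T^2$, split $f=f_1+f_2$, where $f_1$ is the restriction of $f$ to the $\dist$-neighbourhood of $B_1$ of radius $1$. By the spectral theorem, the total contribution of $f_1$ is $O(\|f_1\|_2^2)=O(\|f\|_p^2)$. By \eqref{eq:rough} and Schur's test,
\[
\|F(L/(rR^2))f_2\|_{L^p(B_1)}\lesssim T^{N+Q}R^{-N}\|f\|_p\leq R^{-1}\|f\|_p
\]
if $N$ is large, so the total contribution of $f_2$ is also $O(\|f\|_p^2)$. This proves \eqref{eq:maximal}.

Finally, $(1+L)^{-N}$ maps $L^2$ to $L^\infty$ for large $N$. Hence $S_R^\kappa f\to f$ uniformly when $f\in C_c^\infty(\Space)$. Convergence almost everywhere for $f\in L^p(\Space)$ follows by density from \eqref{eq:maximal}.
\end{proof}

\section{Focusing waves and divergence}

As in \cite{MMNG}, the lower bounds come from a region of phase space where $L$ is elliptic. Fix $\phi\in C_c^\infty(1/2,3/2)$ with $\phi\geq0$ and $\phi(1)>0$, and set, for small $h>0$,
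\[
W_h=\hat\phi\Bigl(\frac{h^2L-1}h\Bigr)=\int\phi(t)\,e^{-it(h^2L-1)/h}\,dt .
\]
We call a function \emph{negligible} if its $L^2$ norm is $O(h^N)$, where $N$ is a fixed number which can be taken as large as we wish.

\begin{lem}\label{lem:focus}
Let $1/(1+\sigma)<\theta<1$ and $r=h^\theta$. There are a Euclidean ball $E\subseteq\Space$ and functions $f_h$, supported in a fixed compact set, such that $\|f_h\|_\infty\lesssim h^{(d-1)/2}$ and $W_hf_h$ is the sum of a negligible function and a function $u_h$ with
\[
|u_h|\gtrsim(h/r)^{(d_1-1)/2}\qquad\text{on }\delta_rE .
\]
\end{lem}
\begin{proof}
Write $x'=(x_1,x_\perp)$ and $\eta=(\eta_\perp,\xi)\in\R^{d_1-1}\times\R^{d_2}$, and let $e_1$ be the first basis vector of $\R^{d_1}$. The symbol $\mathcal H(x',\zeta,\xi)$ of $L$ is $|\zeta|^2+V(x',\xi)$ in case (G) and $|\zeta+\frac12J_\xi x'|^2$ in case (M). Consider the eikonal equation
\[
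\mathcal H(x',\nabla_{x'}\Psi(x',\eta),\xi)=1,\qquad\Psi|_{x_1=0}=\langle x_\perp,\eta_\perp\rangle .
\]
For $\eta=0$ it has the solution $x_1$, whose characteristics are the lines parallel to $e_1$. For small $\eta$, the method of characteristics therefore gives a nearby solution on $\{|x'|\leq10\}$, smooth in $(x',\eta)$. Put $\Phi(x,\eta)=\Psi(x',\eta)+\langle x'',\xi\rangle$.

We expand the eikonal equation in powers of $\eta$. The part of $\Phi$ which is linear in $\eta$ is $\langle x_\perp,\eta_\perp\rangle+\langle x'',\xi\rangle$, plus $\frac12x_1\langle J_\xi e_1,x'\rangle$ in case (M). So $\nabla_\eta\Phi(x,0)=0$ only on the axis $x_\perp=0$, $x''=0$. On this axis, the part which is quadratic in $\eta$ is
\[
-\frac12\int_0^{x_1}\bigl(|\eta_\perp|^2+V(se_1,\xi)\bigr)\,ds\qquad\text{or}\qquad-\frac12\int_0^{x_1}|(0,\eta_\perp)+sJ_\xi e_1|^2\,ds
\]
in cases (G) and (M), respectively. Both forms are definite when $x_1\neq0$.

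Let $b\geq0$ be smooth, supported in the Euclidean unit ball centred at $(-2e_1,0)$, and positive at the centre. Let $\chi\geq0$ be smooth, with $\chi(0)>0$ and sufficiently small support. Define
\[
f_h(x)=b(x)\int_{\R^{d-1}}e^{i\Phi(x,\eta)/h}\chi(\eta)\,d\eta .
\]
For each $x\in\supp b$, the point $\eta=0$ is either not critical for $\Phi(x,\cdot)$ or nondegenerate. So stationary phase and compactness give $\|f_h\|_\infty\lesssim h^{(d-1)/2}$.

Let $Z$ be the vector field on $\Space$ with components $(\nabla_{\zeta,\xi}\mathcal H)(x',\nabla_x\Phi)$. By the eikonal equation, for any amplitude $b_t$ supported where $|x'|<10$,
\[
\Bigl(i\partial_t-\frac{h^2L-1}h\Bigr)\bigl(b_te^{i\Phi/h}\bigr)=e^{i\Phi/h}\Bigl(i\partial_t+iZ+\frac i2\operatorname{div}Z-hL\Bigr)b_t .
\]
We solve the resulting transport equations for $b_t=\sum_{j\leq N}h^jb_t^{(j)}$, with $b_0=b$ and $0\leq t\leq2$. For small $\eta$ the supports stay in a compact subset of $\{|x'|<10\}$. By Duhamel's formula, $W_hf_h$ differs by a negligible function from
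\[
u_h(x)=\int e^{i\Phi(x,\eta)/h}\,c_h(x,\eta)\,\chi(\eta)\,d\eta,\qquad c_h=\int\phi(t)\,b_t\,dt .
\]
As $h\to0$, $c_h$ converges in $C^\infty$ to a real function $c_0$. When $\eta=0$, the field $Z$ is divergence free and equals $2\partial_{x_1}$ on the axis. So $c_0(0,0)=\int\phi(t)\,b(-2te_1,0)\,dt>0$, and we may assume that $c_0(0,\cdot)>0$ on $\supp\chi$.

Let $\Psi_0=\langle x_\perp,\eta_\perp\rangle+x_1(1-|\eta_\perp|^2)^{1/2}$. Since $\mathcal H=|\zeta|^2+O(|x'|^\sigma)$ near $x'=0$,
\[
\langle\nabla_{x'}(\Psi+\Psi_0),\nabla_{x'}(\Psi-\Psi_0)\rangle=O(|x'|^\sigma).
\]
Also $\Psi=\Psi_0$ on the hyperplane $x_1=0$, to which $\nabla_{x'}(\Psi+\Psi_0)$ is transversal. Hence $\Psi-\Psi_0=O(|x'|^{1+\sigma})$ for every small $\eta$, and by smoothness the same holds for its derivatives in $\eta$. For $z$ in a bounded set, therefore,
\[
\Phi(\delta_rz,\eta)/h=(r/h)\,\Psi_0(z',\eta_\perp)+O(r^{1+\sigma}/h),
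\]
where the error bound holds for all derivatives in $\eta$. By the choice of $\theta$, we have $r^{1+\sigma}/h\to0$ and $r/h\to\infty$. Thus
\[
u_h(\delta_rz)=\int_{\R^{d_1-1}}e^{i(r/h)\Psi_0(z',\eta_\perp)}\,q_{h,z}(\eta_\perp)\,d\eta_\perp,
\]
where $q_{h,z}\to\int c_0(0,\eta)\chi(\eta)\,d\xi$ in $C_c^\infty$, uniformly in $z$. The limit is positive near $\eta_\perp=0$. Let $E$ be a small ball centred at $(e_1,0)$. For $z\in E$, the only critical point of the phase is $\eta_\perp=z_\perp/|z'|$, which is nondegenerate and close to $0$. Stationary phase gives $|u_h(\delta_rz)|\sim(h/r)^{(d_1-1)/2}$. If $d_1=1$ there is no integration, and the conclusion is immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}(ii)]The Fourier transform of the distribution $s_+^\kappa$ is smooth and does not vanish away from $0$, and $0\notin\supp\phi$. So there is a Schwartz function $\Theta$ such that $\hat\phi(s)=\int\Theta(\tau)(\tau-s)_+^\kappa\,d\tau$. It follows that, up to an error which is $O(h^N)$ in operator norm on $L^2$,
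\begin{equation}\label{eq:subordination}
W_h=h^{-\kappa}\int_{|h\tau|\leq1/2}\Theta(\tau)\,(1+h\tau)^\kappa\,S^\kappa_{\sqrt{1+h\tau}/h}\,d\tau .
\end{equation}
Let $\chi\in C_c^\infty(1/2,2)$ equal $1$ near $1$. Then $W_h(1-\chi(h^2L))f_h$ is negligible. Put $g_h=(\chi(h^2L)f_h)\circ\delta_r$ and $R_h=r/h$. The function $g_h\in L^2(\Space)$ has $L$-spectrum in $[R_h^2/2,2R_h^2]$, and by \eqref{eq:schwartz}
\[
\|g_h\|_p\lesssim r^{-Q/p}h^{(d-1)/2}.
\]
By Lemma~\ref{lem:focus}, \eqref{eq:subordination}, Chebyshev's inequality and homogeneity,
\[
\sup_{R_h^2/2\leq R^2\leq2R_h^2}|S_R^\kappa g_h|\gtrsim h^\kappa(h/r)^{(d_1-1)/2}
\]
on a subset of $E$ of measure at least $|E|/2$. The quotient of the last two right-hand sides is $h^{\kappa-k(\theta)}$, where
\[
k(\theta)=\frac{d_2}2+\theta\Bigl(\frac{d_1-1}2-\frac Qp\Bigr).
\]
The numbers $k(1/(1+\sigma))$ and $k(1)$ are the second and the third term in the definition of $\kappa(p)$. Since $0<\kappa<\kappa(p)$, we can choose $\theta\in(1/(1+\sigma),1)$ with $k(\theta)>\kappa$. Then both the quotient and $R_h$ tend to $\infty$ as $h\to0$.

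If $g\in L^2(\Space)$ has bounded $L$-spectrum, then $\sup_R\|S_R^\kappa g\|_\infty<\infty$. So we can choose inductively multiples $G_n$ of functions $g_{h_n}$ such that, with $R_n=R_{h_n}$, we have $R_{n+1}\geq4R_n$, $\|G_n\|_p\leq2^{-n}$, and
\[
\sup_{R_n^2/2\leq R^2\leq2R_n^2}|S_R^\kappa G_n|\geq n+\sum_{j<n}\sup_R\|S_R^\kappa G_j\|_\infty
\]
on a set $E_n\subseteq E$ with $|E_n|\geq|E|/2$. Let $f=\sum_nG_n\in L^p(\Space)$. For $F\in C_c^\infty(\R)$, the function $F(L)f$ is a finite sum of $L^2$ functions, and $S_R^\kappa f=\sum_{j\leq n}S_R^\kappa G_j$ when $R^2\leq2R_n^2$. Hence $\limsup_{R\to\infty}|S_R^\kappa f|=\infty$ at all points which belong to infinitely many $E_n$. These points form a set of measure at least $|E|/2$.
\end{proof}

The same example shows that the order in Theorem~\ref{thm:weak} is optimal. Suppose that $S_1^\kappa$ is of weak type $(1,1)$ for some $\kappa\geq0$. By interpolation, duality and homogeneity, the operators $S_R^\kappa$ are uniformly bounded on $L^p(\Space)$ for each $p\in[2,\infty)$. Applying \eqref{eq:subordination} to $f_h$ gives $(h/r)^{(d_1-1)/2}r^{Q/p}\lesssim h^{-\kappa}h^{(d-1)/2}$, that is, $\kappa\geq k(\theta)$. Letting $\theta\to1$ and $p\to\infty$, we obtain $\kappa\geq(d-1)/2$.

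\end{document}
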